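\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\title[Stability thresholds of complete intersections]{Stability thresholds of Fano complete intersections of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a lower bound for the $\delta$-invariant of every smooth Fano complete intersection.
The bound is asymptotically sharp as the average degree of the equations grows, uniformly in the dimension and the codimension.
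As an application, for every $\varepsilon>0$ we prove that all smooth $n$-dimensional Fano complete intersections
of index at most $(1-\varepsilon)n$ are K-stable once their average degree exceeds a constant depending only on $\varepsilon$.
\end{abstract}

\maketitle

We work over the field of complex numbers.

\section{Introduction}
\label{section:intro}

Let $X=\{f_1=\cdots=f_c=0\}\subset\mathbb{P}^N$ be a smooth complete intersection of dimension $n=N-c\geqslant 2$,
where $c\geqslant 1$ and $f_j$ is a form of degree $d_j\geqslant 2$. Let $H$ be the hyperplane class. Set
$$
d=d_1\cdots d_c,\qquad e=\sum_{j=1}^c(d_j-1),\qquad r=n+1-e.
$$
Then $H^n=d$ and $-K_X\sim rH$. We always assume that $e\leqslant n$, so that $X$ is a Fano variety.
We call $r$ its index, and $(d_1+\cdots+d_c)/c$ its \emph{average degree}.

\begin{conjecture}[{\cite[Conjectures 1.1 and 1.2]{CDG}, cf. \cite[Problem 6]{XZ}}]
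\label{conjecture:main}
If $X$ is not a quadric, then $X$ is K-stable.
\end{conjecture}

For hypersurfaces, this is known if $r\leqslant 2$ \cite{Fujita,AZ1} or $n\geqslant r^3$ \cite{AZ2},
and if $d\leqslant 4$ or $n\leqslant 2d$, see \cite{LiuXu} and the references there.
In higher codimension, the conjecture holds for a general member of each family \cite{CDG}.
For all smooth members, it is known for intersections of two quadrics \cite{AGP} and in several cases of index one,
notably if $n\geqslant 10c$ \cite{Zhuang} or if $X$ has multidegree $(2,n)$ \cite{Hu}.

To prove that $X$ is K-stable, it is enough to show that $\delta(X)>1$, where $\delta(X)$ is the stability threshold \cite{FO,BJ}.
So, a quantitative form of the conjecture asks how small $\delta(X)$ can be in a given family.
Abban and Zhuang computed the contribution of a generalized Eckardt point of a hypersurface \cite{AZ1}.
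The analogous example in higher codimension is the following.

\begin{example}
\label{example:Eckardt}
Let $f_j=x_0^{d_j-1}x_{n+j}+g_j(x_1,\ldots,x_N)$, where $g_j$ is a general form of degree $d_j$.
Then $X$ is smooth at $P=[1:0:\cdots:0]$, and it is smooth elsewhere by Bertini's theorem.
The blow up of $P$ gives
$$
\frac{1}{\delta(X)}\geqslant\frac{r(n+e)}{n(n+1)}=1-\frac{e(e-1)}{n(n+1)},
$$
see Lemma~\ref{lemma:Eckardt}.
\end{example}

Our main result says that no smooth member is much worse than this one.

\begin{theorem}
\label{theorem:main}
For every smooth Fano complete intersection $X$, one has
$$
\frac{1}{\delta(X)}\leqslant 1-\frac{e(e-1)}{n(n+1)}+\frac{1000\sqrt{e\log_2 d}}{n}.
$$
\end{theorem}

If $\bar d$ is the average degree, then $e=c(\bar d-1)$ and $d\leqslant \bar d^{\,c}$, so that
\begin{equation}
\label{equation:average}
\frac{\log_2d}{e}\leqslant\frac{\log_2\bar d}{\bar d-1}.
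\end{equation}
Hence the error term in Theorem~\ref{theorem:main} tends to zero as $\bar d\to\infty$, whatever $n$ and $c$ are.
Together with Example~\ref{example:Eckardt}, this determines the smallest threshold in the limit.

\begin{corollary}
\label{corollary:limit}
Consider a sequence of families of Fano complete intersections such that the average degree tends to infinity and $r/n\to\rho$.
Then the infimum of $\delta(X)$ over the smooth members of the family tends to
$$
\frac{1}{\rho(2-\rho)},
$$
which is understood as $+\infty$ if $\rho=0$.
\end{corollary}

We also obtain the following cases of Conjecture~\ref{conjecture:main}.

\begin{corollary}
\label{corollary:stable}
Suppose that $e^3\geqslant 10^7n^2\log_2d$. Then $X$ is K-stable, and it admits a K\"ahler--Einstein metric.
In particular, this holds in each of the following cases:
\begin{enumerate}
\item $r\leqslant(1-\varepsilon)n$ for some $\varepsilon>0$, and the average degree $\bar d$ satisfies $\bar d-1\geqslant 10^7\varepsilon^{-2}\log_2\bar d$;
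\item $X$ is a hypersurface of degree $d\geqslant 1+216\big(n^2\log_2(n+1)\big)^{1/3}$.
\end{enumerate}
\end{corollary}

There is no restriction on the codimension in $(1)$, and most of the equations may even be quadrics.
For large $n$, assertion $(2)$ improves the range $d\geqslant n/2$ of \cite{LiuXu}.

\begin{remark}
We do not prove Conjecture~\ref{conjecture:main} in full.
Theorem~\ref{theorem:main} does not give K-stability if the average degree is small, or if $r$ is very close to $n$.
We have not tried to optimize the constants, and Corollary~\ref{corollary:stable} applies only in very large dimensions.
\end{remark}

Here is the idea of the proof. At each point of $X$, the Taylor components of $f_1,\ldots,f_c$ of degrees $2,\ldots,k$ are forms on the tangent space.
Their resultant is a tensor $R_k$ on $X$, which has a normalized order of vanishing $\gamma_k(E)$ along every prime divisor $E$ over $X$, see Definition~\ref{definition:gamma}.
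Let $A(E)$ be the log discrepancy of $E$, and let $S(E)$ be the expected order of vanishing of $H$ along $E$.
By computing a generalized Wronskian in a basis made of Pukhlikov's hypertangent divisors \cite{Pukhlikov}, we prove

\begin{theorem}
\label{theorem:S}
For every prime divisor $E$ over $X$, one has
$$
(n+1)S(E)\leqslant A(E)+\sum_{k\geqslant 2}\frac{\gamma_k(E)}{k(k-1)}.
$$
\end{theorem}

The invariants of $R_k$ span linear systems on $X$.
Since $X$ is smooth, these linear systems have small base loci, and this bounds $\gamma_k(E)$ in terms of $A(E)$.

The paper is organized as follows. In Section~\ref{section:preliminaries}, we fix notation and estimate singularities of linear systems on $X$.
In Section~\ref{section:loci}, we bound the loci where the tensors $R_k$ degenerate.
We prove Theorem~\ref{theorem:S} in Section~\ref{section:S}, and we prove Theorem~\ref{theorem:main} and Corollary~\ref{corollary:stable} in Section~\ref{section:proof}.

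\section{Preliminaries}
\label{section:preliminaries}

Let $E$ be a prime divisor over $X$. For $m\geqslant 1$, set
$$
S_m(E)=\frac{1}{m\,h^0(\mathcal{O}_X(m))}\max\sum_{i}\mathrm{ord}_E(\sigma_i),
$$
where the maximum is taken over all bases $\{\sigma_i\}$ of $H^0(\mathcal{O}_X(m))$.
By \cite{BJ}, the limit $S(E)=\lim S_m(E)$ exists, and
\begin{equation}
\label{equation:delta}
\frac{1}{\delta(X)}=\sup_E\frac{rS(E)}{A(E)}.
\end{equation}
If $\delta(X)>1$, then $X$ is K-stable \cite{FO,BJ}, so that it admits a K\"ahler--Einstein metric \cite{CDS,Tian}.

\begin{lemma}
\label{lemma:Eckardt}
In Example~\ref{example:Eckardt}, let $E$ be the exceptional divisor of the blow up of $P$.
Then $A(E)=n$ and $(n+1)S(E)\geqslant n+e$.
\end{lemma}

\begin{proof}
The $n+1$ linear forms $x_0,x_{c+1},\ldots,x_N$ have no common zeros on $X$.
Thus, the homogeneous coordinate ring of $X$ is a finite free module over the polynomial ring they generate.
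Using the resulting bases, we see that $(n+1)S(E)$ is at least the sum of the orders of these forms along $E$.
The forms $x_{c+1},\ldots,x_n$ have order at least $1$, and $x_{n+j}$ has order at least $d_j$. This gives $n-c+\sum d_j=n+e$.
\end{proof}

\subsection{Resultants}
Let $Y\subset\mathbb{C}^{N+1}\setminus\{0\}$ be the punctured cone over $X$.
For $y\in Y$, let $T_y\subset\mathbb{C}^{N+1}$ be the tangent space of $Y$. It has dimension $n+1$, and it contains $y$. Write
$$
f_j(y+\xi)=\sum_{i=0}^{d_j}f_{j,i}(y;\xi),
$$
where $f_{j,i}$ has degree $d_j-i$ in $y$ and degree $i$ in $\xi$. Both $f_{j,0}$ and $f_{j,1}$ vanish if $y\in Y$ and $\xi\in T_y$.
For $k\geqslant 2$, let $I_k$ be the set of pairs $(j,i)$ with $2\leqslant i\leqslant\min\{k,d_j\}$, and set
$$
e_k=|I_k|,\qquad \mu_k=\sum_{(j,i)\in I_k}\frac{d_j}{i},\qquad D_k=\prod_{(j,i)\in I_k}i.
$$
Then $c\leqslant e_k\leqslant e$. For $\xi_1,\ldots,\xi_{e_k}\in T_y$, let
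$$
R_k(y;\xi_1,\ldots,\xi_{e_k})
$$
be the resultant of the $e_k$ forms $f_{j,i}(y;z_1\xi_1+\cdots+z_{e_k}\xi_{e_k})$, where $(j,i)\in I_k$, in the variables $z_1,\ldots,z_{e_k}$.
We refer to \cite[Chapter 3]{CLO} for resultants. The function $R_k$ has the following properties.
\begin{enumerate}
\item[(R1)] It is homogeneous of degree $D_k(\mu_k-e_k)$ in $y$.
\item[(R2)] A change of the frame $\xi_1,\ldots,\xi_{e_k}$ by a matrix $M$ multiplies it by $\det(M)^{D_k}$.
Hence it is a form of degree $D_k$ in the coordinates of $\xi_1\wedge\cdots\wedge\xi_{e_k}$.
\item[(R3)] It does not change if we add multiples of $y$ to $\xi_1,\ldots,\xi_{e_k}$.
\end{enumerate}
The last property holds because $f_{j,i}(y;\xi+\lambda y)-f_{j,i}(y;\xi)$ is a linear combination of the products $\lambda^{i-i'}f_{j,i'}(y;\xi)$ with $i'<i$.

\subsection{Singularities of linear systems}
Define a vector bundle $\mathcal{E}$ on $X$ by the exact sequence
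$$
0\longrightarrow\bigoplus_{j=1}^c\mathcal{O}_X(-d_j)\longrightarrow\mathcal{O}_X(-1)^{N+1}\longrightarrow\mathcal{E}\longrightarrow 0,
$$
where the first map is the Jacobian matrix. The Euler sequence shows that $\Omega_X^p$ is a subbundle of $\wedge^p\mathcal{E}$.
Moreover, we have the Koszul resolution
\begin{equation}
\label{equation:Koszul}
0\longrightarrow\mathcal{K}_p\longrightarrow\cdots\longrightarrow\mathcal{K}_0\longrightarrow\wedge^p\mathcal{E}\longrightarrow 0,
\end{equation}
where every $\mathcal{K}_i$ is a direct sum of line bundles $\mathcal{O}_X(-b)$ with $b\geqslant p$.

\begin{lemma}
\label{lemma:Bezout}
Let $\mathcal{M}\subset|mH|$ be a linear system whose base locus has codimension at least $l$, where $1\leqslant l\leqslant n$. Then
$$
\mathrm{ord}_E(\mathcal{M})\leqslant\frac{m\,d^{1/l}}{l}A(E).
$$
\end{lemma}

\begin{proof}
Let $P$ be a base point, and let $X'$ be the intersection of $X$ with $n-l$ general hyperplanes through $P$.
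Then $X'$ is smooth at $P$, and $P$ is an isolated base point of $\mathcal{M}|_{X'}$.
By B\'ezout's theorem, the Samuel multiplicity at $P$ of the base ideal of $\mathcal{M}|_{X'}$ is at most $m^ld$.
By \cite{dFEM}, this multiplicity is at least $(l/\mathrm{lct}_P(X',\mathcal{M}|_{X'}))^l$.
So, inversion of adjunction gives $\mathrm{lct}_P(X,\mathcal{M})\geqslant l/(md^{1/l})$.
\end{proof}

This estimate is weak if $l$ is small. In that case, we first pass to a multiplier ideal.
Nadel vanishing is combined with the inequalities of \cite{dFEM} in a related way in \cite{Zhuang}.

\begin{lemma}
\label{lemma:Nadel}
Let $\mathcal{M}\subset|mH|$ be a linear system whose base locus has codimension at least $r$. Then
$$
\mathrm{ord}_E(\mathcal{M})\leqslant\frac{9m}{r}A(E).
$$
\end{lemma}

\begin{proof}
Take a rational number $0<t<r$. Let $\mathcal{J}$ be the multiplier ideal of $\frac{t}{m}\mathcal{M}$, and let $V$ be the subscheme it defines.
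Nadel vanishing \cite[\S 9.4]{Lazarsfeld} gives $H^i(X,\mathcal{J}(b))=0$ for $i\geqslant 1$ and $b\geqslant 0$.
Thus, $\mathcal{J}(n)$ is globally generated by Castelnuovo--Mumford regularity, and
\begin{equation}
\label{equation:vanishing}
H^i\big(V,\mathcal{O}_V(b)\big)=0\quad\text{for $i\geqslant 1$ and $b\geqslant 0$}.
\end{equation}

Suppose that $V$ has codimension $p<\frac{n}{2}$. Since $V$ is supported in the base locus, we have $p\geqslant r$.
Dualize \eqref{equation:Koszul}, twist it by $\mathcal{O}_X(-r)$, and restrict it to $V$.
Since $n-2p\geqslant 1$, it follows from \eqref{equation:vanishing} that $H^{n-p}(V,\wedge^p\mathcal{E}^\vee(-r)|_V)=0$.
But $\Omega_X^{n-p}\cong\wedge^pT_X(-r)$ is a quotient of $\wedge^p\mathcal{E}^\vee(-r)$, and $\dim V=n-p$. Therefore
$$
H^{n-p}\big(V,\Omega_X^{n-p}\big|_V\big)=0.
$$
Let $Z$ be a resolution of an $(n-p)$-dimensional component of $V_{\mathrm{red}}$.
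The pull back $H^{n-p}(X,\Omega_X^{n-p})\to H^{n-p}(Z,\Omega_Z^{n-p})$ factors through the above group,
but it does not kill $c_1(H)^{n-p}$. This is a contradiction.

So, either $V$ is empty, or it has codimension at least $\frac{n}{2}$. Note that $d\leqslant 2^e\leqslant 2^n$.
Applying Lemma~\ref{lemma:Bezout} with $l=\lceil n/2\rceil$ to the sections of $\mathcal{J}(n)$, we get $\mathrm{ord}_E(\mathcal{J})\leqslant 8A(E)$.
On the other hand, $\mathrm{ord}_E(\mathcal{J})\geqslant\frac{t}{m}\mathrm{ord}_E(\mathcal{M})-A(E)$ by the definition of $\mathcal{J}$.
It remains to let $t\to r$.
\end{proof}

\section{Degeneracy loci}
\label{section:loci}

The goal of this section is to bound the locus where $R_k$ vanishes, and the larger locus where it vanishes on a subspace of small codimension.

The first bound is a statement about lines. It is close to the de Jong--Debarre conjecture, proved for hypersurfaces in \cite{Yu}.
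We apply to a cone of lines the vanishing argument that is used to prove stability of the tangent bundle, cf. \cite{PW}.

\begin{proposition}
\label{proposition:lines}
There is a closed subset $\Sigma\subset X$ of codimension at least $r$ such that
$R_k(y;\,\cdot\,)$ is not identically zero on $T_y^{e_k}$ for every $k\geqslant 2$ and every $[y]\notin\Sigma$.
\end{proposition}

\begin{proof}
The $e$ forms $f_{j,i}(y;\,\cdot\,)$ with $i\geqslant 2$ cut out in $T_y$ the cone swept out by the lines in $X$ through $[y]$.
Let $\Sigma$ be the set of points where these lines form a family of dimension at least $r-1$.
If $[y]\notin\Sigma$, then our forms are a regular sequence on $T_y$. The same is true for any subset of them, so that $R_k(y;\,\cdot\,)\ne 0$.

Suppose that $\Sigma$ has a component $Z$ of dimension at least $n-r+1$.
Choose an irreducible closed family of pointed lines $(x,\ell)$ that dominates $Z$ with general fibers of dimension $g\geqslant r-1$.
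Let $F$ be its image in the Grassmannian. Then $\dim F\geqslant\dim Z+g-1\geqslant n-1$.
Let $W\subset X$ be the variety swept out by $F$, and let $p$ be its codimension.

For a general $(x,\ell)$, let $\mathcal{T}\subset T_X|_\ell$ be the subbundle that coincides with $T_W$ at general points of $\ell$.
The deformations of $\ell$ in $F$, together with reparametrizations, give sections of $\mathcal{T}$ that span it at a general point. Thus, $\mathcal{T}$ is nef.
The deformations and reparametrizations that fix $x$ give $g+2$ independent sections vanishing at $x$. Hence
$$
\deg\mathcal{T}=h^0\big(\ell,\mathcal{T}(-1)\big)\geqslant g+2\geqslant r+1.
$$
Since $\deg T_X|_\ell=r$, we get $p\geqslant 1$, and the annihilator $\mathcal{T}^\perp\subset\Omega_X^1|_\ell$ has degree $a\geqslant 1$.

Let $w$ be a general point of $W$, and let $G$ be a resolution of a component of the family of lines of $F$ through $w$.
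Then $\dim G=\dim F+1-(n-p)\geqslant p$, and a general member of $G$ is a general member of $F$.
Let $C\to G$ be the universal $\mathbb{P}^1$-bundle, and let $\pi\colon C\to X$ be the natural map.
Then $\pi$ is generically finite onto its image, and it contracts a section $G_0\subset C$ to $w$.

The determinant of the conormal bundle of the smooth locus of $W$ defines a saturated subsheaf $\mathcal{L}\subset\pi^*\Omega_X^p$ of rank one.
It is a line bundle, and it has degree $a$ on a general fiber of $C\to G$.
Since $W$ is smooth at $w$, this line bundle is trivial on $G_0$. Therefore $\mathcal{L}\cong\pi^*\mathcal{O}_X(a)$, which gives
$$
H^0\big(C,\pi^*\Omega_X^p(-a)\big)\ne 0.
$$
However, $\pi^*H$ is nef and big and $\dim C>p$.
So, $H^i(C,\pi^*\mathcal{O}_X(-b))=0$ for $i\leqslant p$ and $b\geqslant 1$ by the Kawamata--Viehweg theorem.
Then \eqref{equation:Koszul} gives $H^0(C,\pi^*(\wedge^p\mathcal{E})(-a))=0$, which is a contradiction.
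\end{proof}

For the second bound, we use restriction to the diagonal, as in \cite{Birch}, and the following elementary fact.

\begin{remark}
\label{remark:top}
Let $V$ be an affine algebraic set defined by polynomials $P_\alpha$ with $\deg P_\alpha\leqslant m_\alpha$, where $m_\alpha\geqslant 1$.
Then $\dim V$ does not exceed the dimension of the cone defined by the components of degree $m_\alpha$ of the polynomials $P_\alpha$.
To see this, intersect the projective closure of $V$ with the hyperplane at infinity.
\end{remark}

\begin{proposition}
\label{proposition:subspaces}
Let $k\geqslant 2$ and $p\geqslant 1$ be integers with $p+e_k\leqslant n+2$.
Let $\Sigma_{k,p}$ be the set of points $[y]\in X$ for which there is a subspace $L\subset T_y$ of codimension $p-1$
such that $R_k(y;\,\cdot\,)$ vanishes on $L^{e_k}$. Then
$$
\dim\Sigma_{k,p}\leqslant 2p+5e_k-5.
$$
\end{proposition}

\begin{proof}
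The set $\Sigma_{k,p}$ is constructible. Take $y$ and $L$ as in its definition, and write $\nabla$ for the gradient in $\xi\in\mathbb{C}^{N+1}$.
The common zero locus in $L$ of the forms $f_{j,i}(y;\,\cdot\,)$ with $(j,i)\in I_k$ meets every $e_k$-dimensional subspace of $L$ nontrivially.
So, it has a component $G$ of codimension at most $e_k-1$ in $L$.
At a smooth point $\xi\in G$, the differentials of these forms are linearly dependent on $L$. This means that
\begin{equation}
\label{equation:relation}
\sum_{(j,i)\in I_k}\lambda_{j,i}\nabla f_{j,i}(y;\xi)=\omega
\end{equation}
for some $\omega\in L^\perp$ and some vector $\lambda$ that has a coordinate equal to $1$.
The pairs $(\lambda,\omega)$ depend on $u=(e_k-1)+(p-1+c)$ parameters, and $\dim G\geqslant N+1-u$.
Hence, for one such pair, the solutions $\xi$ of \eqref{equation:relation} form a set of dimension at least $N+1-2u$.
Let $i$ be the largest index such that some $\lambda_{j,i}$ is nonzero, and set $\lambda_j=\lambda_{j,i}$. By Remark~\ref{remark:top}, the solutions of
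\begin{equation}
\label{equation:top-relation}
\sum_{j\colon d_j\geqslant i}\lambda_j\nabla f_{j,i}(y;\xi)=0
\end{equation}
also form a set of dimension at least $N+1-2u$.

Now let $[y]$ vary in $\Sigma_{k,p}$, keeping one coordinate of $y$ equal to $1$.
Up to scaling, the vector $(\lambda_j)$ depends on at most $c-1$ parameters.
Thus, we can fix $i$ and $(\lambda_j)\ne 0$ such that the set of pairs $(y,\xi)\in Y\times\mathbb{C}^{N+1}$ satisfying \eqref{equation:top-relation} has dimension at least
$$
\dim\Sigma_{k,p}-(c-1)+N+1-2u.
$$

Let $d'$ be the largest degree $d_j$ with $\lambda_j\ne 0$. By Remark~\ref{remark:top}, this number is at most the dimension of the cone in $\mathbb{C}^{2N+2}$ given by
$$
f_1(y)=\cdots=f_c(y)=0,\qquad \sum_{j\colon d_j=d'}\lambda_j\nabla f_{j,i}(y;\xi)=0.
$$
For $\xi=y$, the last sum is $\binom{d'-1}{i-1}\sum_{d_j=d'}\lambda_j\nabla f_j(y)$, which is nonzero on $Y$ because $X$ is smooth.
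So, the cone meets the diagonal only at the origin, and its dimension is at most $N+1$. We conclude that
$$
\dim\Sigma_{k,p}\leqslant 2u+c-1=2p+2e_k+3c-5\leqslant 2p+5e_k-5.\qedhere
$$
\end{proof}

\section{Proof of Theorem~\ref{theorem:S}}
\label{section:S}

We will bound the orders of vanishing of the elements of a basis by one determinant of their Taylor coefficients, as in the determinant method of \cite{BP}.
We start with the algebra that is needed to estimate this determinant.

\subsection{Products of forms}
\label{subsection:products}
In this subsection, $K$ is any field with a valuation $v$, and $n$ is any number of variables.
Let $h_1,\ldots,h_l\in K[z_1,\ldots,z_n]$ be forms of degrees $1\leqslant i_1\leqslant\cdots\leqslant i_l$, where $l\leqslant n$.
For $k\leqslant l$, let $\mathrm{Res}_k$ be the resultant of $h_1,\ldots,h_k$ restricted to $z_{k+1}=\cdots=z_n=0$.
Suppose that all these resultants are nonzero. Define real numbers $s_1,\ldots,s_l$ by
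\begin{equation}
\label{equation:s}
\frac{s_1}{i_1}+\cdots+\frac{s_k}{i_k}=\frac{v(\mathrm{Res}_k)}{i_1\cdots i_k}.
\end{equation}

Let $b$ run through a set of forms in $z_1,\ldots,z_l$ that gives a basis of the quotient of $K[z_1,\ldots,z_n]$ by $(h_1,\ldots,h_l,z_{l+1},\ldots,z_n)$. The products
\begin{equation}
\label{equation:basis}
h_1^{a_1}\cdots h_l^{a_l}\,b\,z_{l+1}^{\beta_{l+1}}\cdots z_n^{\beta_n}
\end{equation}
form a basis of $K[z_1,\ldots,z_n]$. Let $\mathcal{B}_\nu$ be the set of those of degree $\nu$.
For $\mathcal{S}\subset\mathcal{B}_\nu$, let $v(\mathcal{S})$ be the smallest valuation of a maximal minor of the matrix of coefficients of $\mathcal{S}$,
where $v(\varnothing)=0$. Set
$$
\Delta(\mathcal{S})=v(\mathcal{S})-\sum_{\mathcal{S}}(a_1s_1+\cdots+a_ls_l).
$$
The first assertion below is a variant of the relation between transfinite diameters and resultants found in \cite{DR}.

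\begin{lemma}
\label{lemma:products}
Let $\omega_1,\ldots,\omega_l$ be real numbers with $\omega_1/i_1\geqslant\cdots\geqslant\omega_l/i_l\geqslant 0$.
For $t\in\mathbb{R}$, let $\mathcal{B}_\nu(t)\subset\mathcal{B}_\nu$ be given by $\sum\omega_ka_k\geqslant t$.
Then there is a constant $C$ such that, for every $\nu\geqslant 0$ and every bounded interval $J\subset\mathbb{R}$, one has
\begin{enumerate}
\item $|\Delta(\mathcal{B}_\nu)|\leqslant C(\nu+1)^{n-1}$,
\item $\int_J\max\{\Delta(\mathcal{B}_\nu(t)),0\}\,dt\leqslant C(\nu+1)^{n-1}(\nu+1+|J|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $l$. For $l=0$, the basis consists of monomials up to a constant factor, and there is nothing to prove. Let $l\geqslant 1$.

First, we reduce to the case $n=l$. Group the products \eqref{equation:basis} and the monomials by their exponents of $z_{l+1},\ldots,z_n$.
The matrix of coefficients becomes block triangular. Its diagonal blocks are the matrices of coefficients for the restrictions of $h_1,\ldots,h_l$ to $z_{l+1}=\cdots=z_n=0$.
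Thus, $\Delta(\mathcal{B}_\nu(t))$ is at most the sum of the corresponding quantities for the blocks, and $\Delta(\mathcal{B}_\nu)$ is equal to such a sum.
There are at most $(\nu+1)^{n-l}$ blocks, which gives the reduction.

Now let $n=l$. Let $\mathcal{B}'_\nu$ be the basis associated with $h_1,\ldots,h_{l-1}$ in the same ring, and let $\Delta'$ be the corresponding function.
The ring $K[z_1,\ldots,z_l]$ is free over $K[h_1,\ldots,h_{l-1}]$, and it has two bases $\{h_l^{a_l}b\}$ and $\{b'z_l^{\beta}\}$. They give two bases of
$$
Q=K[z_1,\ldots,z_l]/(h_1,\ldots,h_{l-1}).
$$
Let $\tau_m$ be the determinant of the first basis of $Q_m$ with respect to the second one.
For $m\gg 0$, we have $\dim Q_m=i_1\cdots i_{l-1}$, and multiplication by $h_l$ and by $z_l^{i_l}$ carries the first and the second basis of $Q_m$, respectively, to those of $Q_{m+i_l}$.
So, the Poisson formula \cite[Chapter 3, Theorem 3.4]{CLO} gives
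$$
\frac{\tau_{m+i_l}}{\tau_m}=\pm\frac{\mathrm{Res}_l}{\mathrm{Res}_{l-1}^{i_l}},
$$
where $\mathrm{Res}_0=1$. The valuation of this ratio is $s_l\dim Q_m$. Hence
\begin{equation}
\label{equation:Poisson}
v(\tau_m)=\sum a_ls_l+O(1),
\end{equation}
where the sum is taken over the first basis of $Q_m$.

Set $\omega'_k=\omega_k-\omega_li_k/i_l$ for $k<l$, and set $t'=t-\omega_l\nu/i_l$. The numbers $\omega'_k$ satisfy the hypothesis of the lemma.
Let $\mathcal{S}(t)\subset\mathcal{B}_\nu$ be given by $\sum_{k<l}\omega'_ka_k\geqslant t'$.
Since $\omega'_k\geqslant 0$, the sets $\mathcal{S}(t)$ and $\mathcal{B}'_\nu(t')$ span the same space.
The transition matrix is block triangular with respect to $(a_1,\ldots,a_{l-1})$, and the determinants of its diagonal blocks are numbers $\tau_m$.
Thus, \eqref{equation:Poisson} gives
$$
\Delta\big(\mathcal{S}(t)\big)=\Delta'\big(\mathcal{B}'_\nu(t')\big)+O\big((\nu+1)^{l-1}\big)
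$$
uniformly in $t$. Taking $t\ll 0$, we obtain $(1)$.

Since $\nu=\sum i_ka_k+\deg b$, the set $\mathcal{S}(t)$ is also given by
$$
\sum_{k\leqslant l}\omega_ka_k\geqslant t-\frac{\omega_l}{i_l}\deg b.
$$
So, it contains $\mathcal{B}_\nu(t)$, and each element of $\mathcal{B}_\nu$ lies in $\mathcal{S}(t)\setminus\mathcal{B}_\nu(t)$ only for $t$ in an interval of bounded length.
The coefficients of the elements of $\mathcal{B}_\nu$ have valuations at least $-O(\nu+1)$. Therefore, the Laplace expansion gives
$$
\Delta\big(\mathcal{B}_\nu(t)\big)\leqslant\Delta\big(\mathcal{S}(t)\big)+O(\nu+1)\,\big|\mathcal{S}(t)\setminus\mathcal{B}_\nu(t)\big|.
$$
The integral of the last term over $\mathbb{R}$ is $O((\nu+1)^l)$, and $(2)$ follows by induction.
\end{proof}

\subsection{Taylor expansions along a divisor}
\label{subsection:Taylor}
We return to the variety $X$. Fix a prime divisor $E$ over $X$.
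Set $K=\mathbb{C}(X)$, $v=\mathrm{ord}_E$ and $A=A(E)$, and let $\mathcal{O}\subset K$ be the valuation ring.
We may assume that the center of $E$ is not contained in $\{x_0=0\}$.
Then the generic point of $X$ is a vector $x=(1,x_1,\ldots,x_N)\in\mathcal{O}^{N+1}$, and we use $x_0$ to regard sections of $\mathcal{O}_X(m)$ as elements of $K$.

Choose \'etale coordinates $t_1,\ldots,t_n$ at a general point of $E$ such that $E=\{t_1=0\}$.
Let $\partial_1,\ldots,\partial_n$ be general complex linear combinations of the derivations
$$
t_1\frac{\partial}{\partial t_1},\ \frac{\partial}{\partial t_2},\ \ldots,\ \frac{\partial}{\partial t_n}.
$$
They commute, and $v(\partial_ag)\geqslant v(g)$ for all $g\in K$. Set $\xi_a=\partial_ax\in\mathcal{O}^{N+1}$.
Then $x,\xi_1,\ldots,\xi_n$ is a basis of $T_x$ over $K$.
Let $\Omega$ be the residue of $dx_0\wedge\cdots\wedge dx_N/(f_1\cdots f_c)$.
This is a nowhere vanishing volume form on $Y$, which is homogeneous of degree $r$. By the definition of the log discrepancy, we have
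\begin{equation}
\label{equation:A}
v\big(\Omega(x,\xi_1,\ldots,\xi_n)\big)=A.
\end{equation}

\begin{definition}
\label{definition:gamma}
Use the basis $x,\xi_1,\ldots,\xi_n$ to write $R_k(x;\,\cdot\,)$ as a polynomial on $T_x^{e_k}$.
We let $\gamma_k(E)$ be the smallest valuation of its coefficients, divided by $D_k$.
\end{definition}

This number is finite by Proposition~\ref{proposition:lines}.
Order the $e$ forms
$$
h_{j,i}(z)=f_{j,i}(x;z_1\xi_1+\cdots+z_n\xi_n),\qquad 2\leqslant i\leqslant d_j,
$$
by increasing degree. By Proposition~\ref{proposition:lines} and (R3), they are a regular sequence in $K[z_1,\ldots,z_n]$.
Since $\partial_1,\ldots,\partial_n$ are general, these forms satisfy the assumptions of Subsection~\ref{subsection:products}, and
$v(R_k(x;\xi_1,\ldots,\xi_{e_k}))=D_k\gamma_k(E)$ for every $k$. So, the numbers $s_{j,i}$ defined by \eqref{equation:s} satisfy
$$
\gamma_k(E)=\sum_{(j,i)\in I_k}\frac{s_{j,i}}{i}.
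$$
Since $\sum_{k\geqslant i}\frac{1}{k(k-1)}=\frac{1}{i-1}$, Theorem~\ref{theorem:S} is equivalent to the inequality
\begin{equation}
\label{equation:goal}
(n+1)S(E)-A+\sum_{j,i}\frac{s_{j,i}}{i}\leqslant\sum_{j,i}\frac{s_{j,i}}{i-1}.
\end{equation}
Here and below, sums involving $s_{j,i}$ are taken over $1\leqslant j\leqslant c$ and $2\leqslant i\leqslant d_j$.

\subsection{The hypertangent basis}
Consider the chart $\{x_0=1\}$ over $K$, and write its points as $x+y$, where $y=(0,y_1,\ldots,y_N)$.
Since $X$ is smooth along the center of $E$, there are vectors $\eta_1,\ldots,\eta_c\in\{0\}\times\mathcal{O}^N$ such that $(f_{j,1}(x;\eta_{j'}))$ is the identity matrix.
Define linear coordinates $(z,u)$ by
$$
y=z_1\xi_1+\cdots+z_n\xi_n+u_1\eta_1+\cdots+u_c\eta_c.
$$
Then $u_j=f_{j,1}(x;y)$. By \eqref{equation:A}, the determinant of the $N\times N$ matrix $(\xi,\eta)$ has valuation $A$. Set
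$$
g_{j,i}=f_{j,1}(x;y)+\cdots+f_{j,i}(x;y),\qquad 1\leqslant i\leqslant d_j,
$$
so that $g_{j,d_j}=f_j(x+y)$. The leading forms of the polynomials $g_{j,i}$, together with $z_{e+1},\ldots,z_n$, are a system of parameters of $K[y]$.
Let $b$ be as in \eqref{equation:basis} for the forms $h_{j,i}$. Then the products
\begin{equation}
\label{equation:G}
\prod_{j,i}g_{j,i}^{a_{j,i}}\cdot b\,z_{e+1}^{\beta_{e+1}}\cdots z_n^{\beta_n}
\end{equation}
of degree at most $m$ form a basis $\mathcal{G}_m$ of $H^0(\mathcal{O}_{\mathbb{P}^N}(m))\otimes K$.
Those with $a_{1,d_1}=\cdots=a_{c,d_c}=0$ give a basis $\mathcal{G}'_m$ of $H^0(\mathcal{O}_X(m))\otimes K$.

We write $\det\mathcal{G}_m$ and $\det\mathcal{G}'_m$ for the determinants of these bases with respect to bases defined over $\mathbb{C}$.
Their valuations are well defined.
For $\kappa\in\mathbb{Z}_{\geqslant 0}^c$, set $m_\kappa=m-\sum\kappa_jd_j$.
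The filtration by the powers of the ideal $(f_1,\ldots,f_c)$ gives
\begin{equation}
\label{equation:filtration}
v(\det\mathcal{G}_m)=\sum_{\kappa\colon m_\kappa\geqslant 0}v\big(\det\mathcal{G}'_{m_\kappa}\big).
\end{equation}

\begin{lemma}
\label{lemma:det-G}
One has
$$
v(\det\mathcal{G}_m)=\sum_{g\in\mathcal{G}_m}\Big(\sum_{j,i}a_{j,i}s_{j,i}-\frac{A}{N}\deg g\Big)+O(m^N).
$$
\end{lemma}

\begin{proof}
Translation by $x$ has determinant $1$, so we may compute the determinant with respect to the monomials in $y$.
By triangularity, we may replace the elements of $\mathcal{G}_m$ by their leading forms, and treat each degree $\nu\leqslant m$ separately.
Apply Lemma~\ref{lemma:products}(1) to the forms $f_{j,i}(x;y)$ with $i\geqslant 2$ in the $N$ variables $(z,u)$. They have the same resultants as the forms $h_{j,i}$.
So, the determinant with respect to the monomials in $(z,u)$ has valuation $\sum_g\sum_{j,i}a_{j,i}s_{j,i}+O((\nu+1)^{N-1})$.
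Finally, the determinant of the monomials of degree $\nu$ in $(z,u)$ with respect to those in $y$ has valuation $-A\nu/N$ times their number.
\end{proof}

\begin{lemma}
\label{lemma:Wronskian}
Let $\mathcal{B}_\nu(t)$ be the set defined in Lemma~\ref{lemma:products} for the forms $h_{j,i}$ and the weights $\omega=(1,\ldots,1)$.
Then, for every basis $\{\sigma_\alpha\}$ of $H^0(\mathcal{O}_X(m))$, one has
$$
\sum_\alpha v(\sigma_\alpha)+v(\det\mathcal{G}'_m)\leqslant\sum_{\nu=0}^{2m}v\big(\mathcal{B}_\nu(\nu-m)\big).
$$
\end{lemma}

\begin{proof}
The operator $\Theta=\exp(z_1\partial_1+\cdots+z_n\partial_n)$ is a homomorphism of $\mathbb{C}$-algebras $K\to K[[z_1,\ldots,z_n]]$.
All coefficients of $\Theta(g)$ have valuation at least $v(g)$. The substitution
$$
y\mapsto\Theta(x)-x=z_1\xi_1+\cdots+z_n\xi_n+\text{terms of higher order}
$$
defines a homomorphism of $K$-algebras $K[y]\to K[[z]]$.
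It kills every $f_j(x+y)$, and it sends $\sigma_\alpha(x+y)$ to $\Theta(\sigma_\alpha)$. Since
$$
g_{j,i-1}=f_j(x+y)-f_{j,i}(x;y)-\cdots-f_{j,d_j}(x;y),
$$
it sends $g_{j,i-1}$ to a series with lowest term $-h_{j,i}$.

Thus, up to sign, the lowest terms of the images of the elements of $\mathcal{G}'_m$ are distinct products \eqref{equation:basis}, in which $h_{j,i}$ has exponent $a_{j,i-1}$.
Each factor $h_{j,i}$ has degree one more than $g_{j,i-1}$.
So, the lowest terms of degree $\nu$ form exactly the set $\mathcal{B}_\nu(\nu-m)$, which is empty for $\nu>2m$.

For every $\nu$, choose monomials of degree $\nu$ whose minor computes $v(\mathcal{B}_\nu(\nu-m))$.
The matrix of coefficients of the images of $\mathcal{G}'_m$ at all chosen monomials is square and block triangular.
The valuation of its determinant is the right hand side of the required inequality.
On the other hand, this determinant equals $\det\mathcal{G}'_m$ times the corresponding minor of the series $\Theta(\sigma_\alpha)$,
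and that minor has valuation at least $\sum v(\sigma_\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:S}]
Apply Lemma~\ref{lemma:Wronskian} in every degree $m_\kappa\geqslant 0$ to a basis with the largest sum of orders, and add the results.
Each integer between $0$ and $m$ occurs as $m_\kappa$ for $O(m^{c-1})$ vectors $\kappa$.
Hence, Lemma~\ref{lemma:products}(2) gives
$$
\sum_{\kappa}\sum_{\nu\leqslant 2m}\Delta\big(\mathcal{B}_\nu(\nu-m_\kappa)\big)\leqslant O(m^{c-1})\sum_{\nu\leqslant 2m}O(m^n)=O(m^N).
$$
Using \eqref{equation:filtration}, we obtain
$$
\sum_{\kappa\colon m_\kappa>0}m_\kappa h^0\big(\mathcal{O}_X(m_\kappa)\big)S_{m_\kappa}(E)+v(\det\mathcal{G}_m)
\leqslant\sum_{g\in\mathcal{G}_m}\sum_{j,i}a_{j,i-1}s_{j,i}+O(m^N).
$$

As $m\to\infty$, the exponents in \eqref{equation:G}, divided by $m$, become equidistributed in an $N$-dimensional simplex.
So, up to $o(m)$, the averages over $\mathcal{G}_m$ of $a_{j,i}$, of $\deg g$, and of $m_\kappa=m-\sum_jd_ja_{j,d_j}$ are, respectively,
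$$
\frac{m}{i(N+1)},\qquad\frac{Nm}{N+1},\qquad\frac{(n+1)m}{N+1}.
$$
Divide the last inequality by $m|\mathcal{G}_m|/(N+1)$, which has order $m^{N+1}$. Using Lemma~\ref{lemma:det-G} and passing to the limit, we get \eqref{equation:goal}.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}
\label{section:proof}

We keep the notation of Subsection~\ref{subsection:Taylor}, and we write $\gamma_k=\gamma_k(E)$.
Our next step is to replace the tensor $R_k$ by a linear system.

\begin{proposition}
\label{proposition:invariants}
Fix $k\geqslant 2$. Suppose that one of the following holds:
\begin{enumerate}
\item $\theta=1$, and $B=\Sigma$ is the set from Proposition~\ref{proposition:lines};
\item $\theta=e_k/p$ for an integer $1\leqslant p\leqslant n$ with $p+e_k\leqslant n+2$, and $B$ is the closure of $\Sigma_{k,p}$.
\end{enumerate}
Then, for some integer $M>0$, there is a linear system $\mathcal{M}\subset|M(\mu_k-e_k+\theta e)H|$ whose base locus is contained in $B$, and
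$$
\mathrm{ord}_E(\mathcal{M})\geqslant M(\gamma_k-\theta A).
$$
\end{proposition}

\begin{proof}
Let $V=\mathbb{C}^{n+1}$, let $U_1$ be the space of forms of degree $D_ke_k$ on $V^{e_k}$, and let $U_2=\mathrm{Hom}(V,\mathbb{C}^{N+1})$.
A point $y\in Y$ and an isomorphism $\phi\colon V\to T_y$ give a point $(\phi^*R_k,\phi)\in U_1\times U_2$.
Since $(n+1)\theta>e_k$, there are positive integers $\alpha$ and $\beta$ such that
$$
\alpha D_ke_k+\beta=(n+1)\theta\alpha D_k.
$$
Set $M=\alpha D_k$. Let $I$ be a nonzero $\mathrm{SL}(V)$-invariant polynomial of bidegree $(\alpha,\beta)$ on $U_1\times U_2$.
If we replace $\phi$ by $\phi\circ g$ with $g\in\mathrm{GL}(V)$, then $I(\phi^*R_k,\phi)$ is multiplied by $\det(g)^{\theta M}$, where $\theta M$ is an integer. Therefore
$$
\Psi_I(y)=\frac{I(\phi^*R_k,\phi)}{\Omega(\phi)^{\theta M}}
$$
does not depend on $\phi$, and it is a regular function on $Y$. Scaling $y$ and $\phi$ together and using (R1), we see that it is homogeneous of degree
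$$
M\mu_k+\beta-r\theta M=M(\mu_k-e_k+\theta e).
$$
Let us evaluate it at the generic point $x$, using the frame $(x,\xi_1,\ldots,\xi_n)$. The entries of this frame lie in $\mathcal{O}$.
So, Definition~\ref{definition:gamma} and \eqref{equation:A} give $v(\Psi_I)\geqslant M(\gamma_k-\theta A)$.

Let $\mathcal{M}$ be spanned by all $\Psi_I$, where $(\alpha,\beta)$ is replaced by a sufficiently divisible multiple.
It remains to show that, for $[y]\notin B$, the pair $(\phi^*R_k,\phi)$ defines a semistable point of $\mathbb{P}(U_1)\times\mathbb{P}(U_2)$ with respect to $\mathcal{O}(\alpha,\beta)$.
Note that $\phi^*R_k\ne 0$ in both cases.

We use the Hilbert--Mumford criterion \cite[Theorem 2.1]{GIT}.
Choose a basis of $V$, and give the dual coordinates weights $w_0\geqslant\cdots\geqslant w_n=0$.
Set $|w|=\sum w_a$, and let $w(R_k)$ be the smallest weight of a monomial of $\phi^*R_k$.
Since $\phi$ is injective, the smallest weight that occurs in $\phi$ is $0$.
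After subtracting $|w|/(n+1)$ from all the weights, we see that the inequality to be checked is
$\alpha w(R_k)\leqslant(\alpha D_ke_k+\beta)|w|/(n+1)$, that is,
$$
w(R_k)\leqslant\theta D_k|w|.
$$

In case $(1)$, this follows from (R2), because every Pl\"ucker coordinate has weight at most $|w|$.
In case $(2)$, the polynomial $\phi^*R_k$ remains nonzero on the subspace where the first $p-1$ coordinates vanish. Hence
$w(R_k)\leqslant D_ke_kw_{p-1}\leqslant D_ke_k|w|/p$, as required.
\end{proof}

Set $q=\log_2d$ and $\eta=\sqrt{q/e}$. Then $q\leqslant e\leqslant n$, so that $0<\eta\leqslant 1$ and $q/n\leqslant\eta$.

\begin{lemma}
\label{lemma:gamma}
For every $k\geqslant 2$, one has
$$
\frac{r}{n+1}\cdot\frac{\gamma_k}{A}\leqslant\frac{r}{n+1}\cdot\frac{\mu_k}{n}+\frac{7\eta\mu_k}{n}+\frac{200e_k}{\eta n}+\frac{180\mu_ke_k}{n^2}.
$$
\end{lemma}

\begin{proof}
Suppose that $e_k>n/20$. Propositions~\ref{proposition:lines} and \ref{proposition:invariants}(1) and Lemma~\ref{lemma:Nadel} give
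$\gamma_k/A\leqslant 1+9(\mu_k+e)/r$. Thus, we have
$$
\frac{r}{n+1}\cdot\frac{\gamma_k}{A}\leqslant 10+\frac{9\mu_k}{n}\leqslant\frac{20e_k}{n}\Big(10+\frac{9\mu_k}{n}\Big),
$$
which implies the assertion.

Suppose now that $e_k\leqslant n/20$. Set $p=\lceil\eta n/8\rceil$ and $\theta=e_k/p$, so that $\theta\leqslant 8e_k/(\eta n)$. Set
$$
\epsilon=\frac{\eta}{4}+\frac{5e_k}{n}\leqslant\frac12,\qquad l=\lceil(1-\epsilon)n\rceil.
$$
By Proposition~\ref{proposition:subspaces}, the set $\Sigma_{k,p}$ has codimension at least $l$.
We have $n/l\leqslant 1+2\epsilon\leqslant 2$ and $d^{1/l}\leqslant 4^{q/n}\leqslant 1+3q/n$. Therefore
$$
\frac{n\,d^{1/l}}{l}\leqslant 1+2\epsilon+\frac{6q}{n}\leqslant\min\Big\{8,\ 1+7\eta+\frac{10e_k}{n}\Big\}.
$$
Now, Proposition~\ref{proposition:invariants}(2) and Lemma~\ref{lemma:Bezout} give
$$
\frac{\gamma_k}{A}\leqslant\theta+(\mu_k+\theta e)\frac{d^{1/l}}{l}\leqslant 9\theta+\frac{\mu_k}{n}\Big(1+7\eta+\frac{10e_k}{n}\Big).
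$$
This implies the assertion, since $9\theta\leqslant 72e_k/(\eta n)$ and $r\leqslant n+1$.
\end{proof}

\begin{lemma}
\label{lemma:sums}
One has
$$
\sum_{k\geqslant 2}\frac{\mu_k}{k(k-1)}=e,\qquad
\sum_{k\geqslant 2}\frac{e_k}{k(k-1)}\leqslant\eta^2e,\qquad
\sum_{k\geqslant 2}\frac{\mu_ke_k}{k(k-1)}\leqslant 4\eta e^2.
$$
\end{lemma}

\begin{proof}
The first sum is $\sum_j\sum_{i=2}^{d_j}\frac{d_j}{i(i-1)}=\sum_j(d_j-1)$.
The second sum is $\sum_j\sum_{i=2}^{d_j}\frac{1}{i-1}$. It is at most $q=\eta^2e$, because $\frac{1}{i-1}\leqslant\log_2\frac{i}{i-1}$.
Finally, we have $\mu_k\leqslant(\sum_jd_j)\ln k\leqslant 2e\ln k$ and $e_k\leqslant e$. So, by the Cauchy--Schwarz inequality, the third sum is at most
$$
2e\Big(\sum_{k\geqslant 2}\frac{e\,e_k}{k(k-1)}\Big)^{1/2}\Big(\sum_{k\geqslant 2}\frac{(\ln k)^2}{k(k-1)}\Big)^{1/2}\leqslant 2e\cdot\eta e\cdot 2.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
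Theorem~\ref{theorem:S} and Lemmas~\ref{lemma:gamma} and \ref{lemma:sums} give
$$
\frac{rS(E)}{A(E)}\leqslant\frac{r}{n+1}\Big(1+\frac{e}{n}\Big)+\frac{7\eta e}{n}+\frac{200\eta e}{n}+\frac{720\eta e^2}{n^2}
\leqslant\frac{r(n+e)}{n(n+1)}+\frac{927\,\eta e}{n}.
$$
We have $r(n+e)=n(n+1)-e(e-1)$ and $\eta e=\sqrt{e\log_2d}$. Since $E$ is arbitrary, the theorem follows from \eqref{equation:delta}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:stable}]
Suppose that $e^3\geqslant 10^7n^2\log_2d$. Then $n\geqslant e\geqslant 10^7$, so that
$$
\frac{1000\sqrt{e\log_2d}}{n}\leqslant\frac{e^2}{\sqrt{10}\,n^2}<\frac{e(e-1)}{n(n+1)}.
$$
Thus, $\delta(X)>1$ by Theorem~\ref{theorem:main}.
In case $(1)$, we have $e\geqslant\varepsilon n$, and the hypothesis follows from \eqref{equation:average}.
In case $(2)$, it follows from $e=d-1$, $d\leqslant n+1$ and $216^3>10^7$.
\end{proof}

\begin{thebibliography}{99}

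\bibitem{AZ1}
H. Abban, Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.

\bibitem{AZ2}
H. Abban, Z. Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. \textbf{172} (2023).

\bibitem{AGP}
C. Arezzo, A. Ghigi, G. P. Pirola, \emph{Symmetries, quotients and K\"ahler--Einstein metrics}, J. Reine Angew. Math. \textbf{591} (2006).

\bibitem{Birch}
B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962).

\bibitem{BJ}
H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem{BP}
E. Bombieri, J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989).

\bibitem{CDG}
L. Campo, K. DeVleming, T. Duarte Guerreiro, \emph{K-stability of complete intersections}, arXiv:2608.09293.

\bibitem{CDS}
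X. Chen, S. Donaldson, S. Sun, \emph{K\"ahler--Einstein metrics on Fano manifolds, I--III}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{CLO}
D. Cox, J. Little, D. O'Shea, \emph{Using algebraic geometry}, 2nd edition, Springer, 2005.

\bibitem{dFEM}
T. de Fernex, L. Ein, M. Musta\c{t}\u{a}, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004).

\bibitem{DR}
L. DeMarco, R. Rumely, \emph{Transfinite diameter and the resultant}, J. Reine Angew. Math. \textbf{611} (2007).

\bibitem{Fujita}
K. Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem{FO}
K. Fujita, Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

\bibitem{Hu}
Y. Hu, \emph{K-stability of a class of smooth Fano complete intersections}, arXiv:2610.03311.

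\bibitem{Lazarsfeld}
R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{LiuXu}
K. Liu, H. Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem{GIT}
D. Mumford, J. Fogarty, F. Kirwan, \emph{Geometric invariant theory}, 3rd edition, Springer, 1994.

\bibitem{PW}
T. Peternell, J. Wi\'sniewski, \emph{On stability of tangent bundles of Fano manifolds with $b_2=1$}, J. Algebraic Geom. \textbf{4} (1995).

\bibitem{Pukhlikov}
A. Pukhlikov, \emph{Birational automorphisms of Fano hypersurfaces}, Invent. Math. \textbf{134} (1998).

\bibitem{Tian}
G. Tian, \emph{K-stability and K\"ahler--Einstein metrics}, Comm. Pure Appl. Math. \textbf{68} (2015).

\bibitem{XZ}
C. Xu, Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

\bibitem{Yu}
C. Yu, \emph{Dimensions of Fano schemes of lines on hypersurfaces}, arXiv:2610.38812.

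\bibitem{Zhuang}
Z. Zhuang, \emph{Birational superrigidity and K-stability of Fano complete intersections of index 1}, Duke Math. J. \textbf{169} (2020).

\end{thebibliography}

\end{document}
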